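\documentclass[letterpaper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
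\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Covering gonality and degree of irrationality]{Covering gonality
  and degree of irrationality of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove the conjecture of Bastianelli, Ciliberto, Flamini and Supino
  that a very general hypersurface of dimension $n$ and degree $d\geq 2n$
  has covering gonality $d-\lfloor(\sqrt{16n+1}-1)/2\rfloor$. We also
  show that this formula holds whenever $d\geq n+96$, which is optimal up
  to the additive constant, and that in this second range the degree of
  irrationality is $d-1$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The gonality of a curve has two basic extensions to a complex projective
variety $X$ of dimension $n$. The degree of irrationality $\irr(X)$ is the
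least degree of a dominant rational map $X\dashrightarrow\CP^n$. The
covering gonality $\covgon(X)$ is the least gonality of a curve through a
general point of $X$. A central problem about these invariants, surveyed
in~\cite{CM}, is to compute them for a very general hypersurface
$X\subset\CP^{n+1}$ of degree $d$. For $n=1$ both equal $d-1$, by a theorem
of M.~Noether.

After the work of Lopez and Pirola~\cite{LP} and of Bastianelli, Cortini
and De~Poi~\cite{BCD} in low dimension, Bastianelli, De~Poi, Ein,
Lazarsfeld and Ullery~\cite{BDELU} proved that $\covgon(X)\geq d-n$ for
$d\geq n+2$, and that $\irr(X)=d-1$ for $d\geq 2n+1$. Bastianelli,
Ciliberto, Flamini and Supino~\cite{BCFS} conjectured that
\begin{equation}\label{eq:formula}
  \covgon(X)\ =\ d-\left\lfloor\frac{\sqrt{16n+1}-1}{2}\right\rfloor
\end{equation}
for $d\geq 2n$. They proved this for $d\geq 2n+2$, except in the
infinitely many dimensions of the form $4k^2+3k$ or $4k^2+5k+1$, where two
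values remained possible. For smaller degrees, lower bounds on $\irr(X)$
that reach into the Fano range are given in~\cite{CS,Fi}.

In this paper we prove the conjecture, and we show that~\eqref{eq:formula}
also holds for all $d\geq n+96$ (Theorem~\ref{th:covgon_main}). For
$d\leq n+1$ the hypersurface is covered by lines, so only the additive
constant can be improved. We then deduce that $\irr(X)=d-1$ for all
$d\geq n+96$ (Theorem~\ref{th:irr_main}).

The threshold $2n$ in the earlier work has two sources. The
Cayley--Bacharach condition forces the fibers of a pencil of degree close
to $d$ to be collinear only when $d$ is about $2n$ or more. The bounds of
Ein and Voisin on the subvarieties of $X$, used to finish the proofs, need
the same range. We obtain collinearity by deforming the pencil together
with $X$, and we replace the second step by estimates on ruled surfaces.

Our tools are the variational method of Clemens, Ein and
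Voisin~\cite{Cl,Ein,Vo}, the theorems of Macaulay and Gotzmann, which Green
applied to Noether--Lefschetz loci in~\cite{Gr}, and a linear version of
Kneser's addition theorem.

Section~\ref{sec:ideas} sets up the deformations, proves a general
inequality for rational curves and states the results.
Section~\ref{sec:pencils} shows that, for $d\geq n+96$, pencils of degree
at most $d$ have collinear fibers. We compute the covering gonality in
Section~\ref{sec:covgon}; for $d\geq 2n$ this does not depend on
Section~\ref{sec:pencils}. The degree of irrationality is treated in
Section~\ref{sec:irr}.


\section{Deformations of curves in a very general hypersurface, the basic
  inequality}
\label{sec:ideas}

Throughout, $n\geq 2$, $S=\C[x_0,\ldots,x_{n+1}]$ and $T=\CP^1$. We fix
$F\in S_d$ whose coefficients are algebraically independent over $\Q$; this
is our meaning of \emph{very general}. Let $k_0$ be the field that they
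generate and $X\subset\CP^{n+1}$ the smooth hypersurface defined by $F$. We
assume that
\begin{equation*}
  a\ :=\ d-n-2\ \geq\ 0,
\end{equation*}
and recall that $\omega_X=\cO_X(a)$. A point $q\in X$ is \emph{generic} if
$k_0(q)$ has transcendence degree $n$ over $k_0$. Very general points of
$X$ are generic.

Projective bundles parametrize quotients, $\cT_M$ is the tangent bundle of
$M$, and $x^+:=\max(x,0)$. The degree of a coherent sheaf on $T$ includes
the length of its torsion. A vector bundle on $T$ is nef exactly when it is
globally generated, and then all its coherent quotients have non-negative
degree.

It is convenient to produce deformations from derivations of the field
$\C$. Let $\partial$ be one, and let $M$ be a smooth variety defined over a
subfield on which $\partial$ vanishes. Differentiating the coordinates of a
point $x\in M(\C)$ gives a tangent vector $\partial x$ at $x$. Let
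$h:\tC\to M$ be a non-constant map from a smooth projective curve. Base
change along $c\mapsto c+\varepsilon\,\partial c$ is a first order
deformation of $h$ with fixed target, so it defines
\begin{equation*}
  \partial h\ \in\ H^0(\tC,N_h),\qquad N_h\ :=\ h^*\cT_M/\cT_{\tC}.
\end{equation*}
This section is $\C$-linear in $\partial$, and its value at $x$ is the
class of $\partial(h(x))$. If $\tC=T$ the source is not deformed either,
and $\partial h$ is a section of $h^*\cT_M$.

In characteristic zero derivations extend to field extensions. This has
two consequences. First, if $M$ is defined over $k_0$, the vectors
$\partial x$ with $\partial|_{k_0}=0$ span a space whose dimension is the
transcendence degree of $k_0(x)$ over $k_0$. Second, we can fix derivations
$\partial_G$, depending linearly on $G\in S_d$, such that $\partial_GF=G$.

The next two lemmas are well known (see~\cite{BCD,BDELU}).

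\begin{lemma}\label{le:adjoint}
  If a non-constant map $h:\tC\to X$ passes through a generic point, then
  $N_h$ is generically generated by global sections and
  $H^0(\tC,\omega_{\tC}(-a))\neq 0$. In particular, no line of $X$ contains
  a generic point.
\end{lemma}

\begin{proof}
  The sections $\partial h$ with $\partial|_{k_0}=0$ generate $N_h$ at that
  point. The exterior product of $dh$ with $n-1$ generically independent
  ones is a non-zero section of $\omega_{\tC}\otimes h^*\omega_X^{-1}$.
\end{proof}

\begin{definition}
  A \emph{pencil} is an integral curve $C\subset X\times T$, non-constant
  over both factors, that contains a point $(q,t_0)$ with $q$ generic. Its
  \emph{degree} $\delta$ is its degree over $T$. It is \emph{collinear} if
  its general fiber, a set of $\delta$ points of $\CP^{n+1}$, lies on a
  line.
\end{definition}

A curve of gonality $c$ through a generic point gives a pencil of degree at
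most $c$, namely the image of its normalization in $X\times T$.

\begin{lemma}\label{le:cb}
  Let $\Gamma$ be the general fiber of a pencil $C$ of degree $\delta$.
  \begin{enumerate}
  \item $\Gamma$ does not impose independent conditions on $S_a$. In
    particular $\delta\geq d-n$.
  \item If $C$ is not collinear and $\delta\leq 2m+1$, then $\Gamma$
    imposes independent conditions on $S_m$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\tC$ be the normalization and $\theta\neq 0$ a section of
  $\omega_{\tC}(-a)$. For $G\in S_a$ the trace of $G\theta$ is a
  holomorphic form on $T$, hence zero. This is a linear relation among the
  values of $G$ on $\Gamma$. Any $a+1$ points impose independent conditions
  on $S_a$, so $\delta\geq a+2$.

  If at most $2m+1$ points fail to impose independent conditions in degree
  $m$, then some line contains $m+2$ of them (apply
  \cite[Proposition~1]{EGH} to a general plane projection). Two such lines
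  would need $2m+3$ points, so the line is unique. The monodromy is
  transitive on $\Gamma$, so the line contains $\Gamma$.
\end{proof}

We now give the form of the method of~\cite{Cl,Ein,Vo} that we will use.
Let $M$ be a smooth projective variety and $E$ a locally free quotient of
$S_d\otimes\cO_M$, both defined over $\Q$. Write $s_G$ for the section of
$E$ given by $G\in S_d$. Let $h:T\to M$ be a non-constant map along which
$s_F$ vanishes. Then $s_F$ has a derivative $\mu:h^*\cT_M\to h^*E$. We put
\begin{equation*}
  \cK\ :=\ \ker(S_d\otimes\cO_T\to h^*E).
\end{equation*}

\begin{theorem}\label{th:principle}
  Assume that $h^*\cT_M$ is nef. For every subsheaf $\cA\subset\ker\mu$
  there is a coherent quotient $\cQ$ of $\cK$ such that
  \begin{equation}\label{eq:principle}
    \begin{split}
      \rk\cQ\ &\leq\ \dim M-\rk E-\rk\cA,\\
      \deg\cQ\ &\leq\ \deg h^*\cT_M-\deg h^*E-\deg\cA.
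    \end{split}
  \end{equation}
  If a generic point of $X$ is algebraic over $k_0(h(t_0))$ for some
  $t_0\in T$, then $\cA$ can be chosen with $\rk\cA\geq n$ and
  $\deg\cA>0$.
\end{theorem}

\begin{proof}
  Define $\nu:S_d\otimes\cO_T\to h^*\cT_M$ by $\nu(G)=\partial_Gh$.
  Applying $\partial_G$ to the identity $s_F\circ h=0$ gives
  $\mu\nu(G)=-h^*s_G$. Hence $\mu$ maps $\cG:=\cA+\operatorname{im}\nu$
  onto $h^*E$, with kernel $\cA+\nu(\cK)$. Take
  $\cQ:=(\cA+\nu(\cK))/\cA$. The sheaf $h^*\cT_M/\cG$ has non-negative rank
  and degree, and~\eqref{eq:principle} follows.

  For the last assertion, let $\cA$ be generated by $dh(\cT_T)$ and the
  sections $\partial h$ with $\partial|_{k_0}=0$. It is globally generated
  and contains $\cO(2)$, so its degree is positive. The image of its fiber
  at $t_0$ contains all the vectors $\partial(h(t_0))$ with
  $\partial|_{k_0}=0$, and these span a space of dimension at least $n$.
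\end{proof}

The nefness hypothesis holds when $M$ is a flag variety. We need one other
case.

\begin{example}\label{ex:scroll}
  A family of lines $L_t$, $t\in T$, is given by an exact sequence
  \begin{equation}\label{eq:lines}
    0\longrightarrow\cI\longrightarrow S_1\otimes\cO_T\longrightarrow\cV
    \longrightarrow 0
  \end{equation}
  with $\cV$ locally free of rank $2$. Suppose that $\sigma:=\deg\cV>0$.
  The summands of $\cI$ have non-positive degrees adding up to $-\sigma$,
  so $\cI(\sigma)$ is nef. On the ruled surface $\CP(\cV)$ let $H$ be the
  hyperplane class, with $H^2=\sigma$, and $\Lambda$ the class of a fiber.
  Suppose that $F$ cuts out a divisor $D_1+D_2$, with both parts effective,
  where $D_1\in|kH+u\Lambda|$, $k\geq 1$, contains no fiber.

  Let $M_k$ be the variety of pairs formed by a line and an effective
  divisor $Z$ of degree $k$ on it, and let $E$ have fibers $H^0(\cO_Z(d))$.
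  Then $\dim M_k-\rk E=2n$, and $D_1$ defines a map $h:T\to M_k$ along
  which $s_F$ vanishes. We have exact sequences
  \begin{gather*}
    0\to(\Sym^k\cV)(u)/\cO_T\to h^*\cT_{M_k}\to\cI^\vee\otimes\cV\to 0,\\
    0\to\cI\cdot S_{d-1}\to\cK\to(\Sym^{d-k}\cV)(-u)\to 0.
  \end{gather*}
  So $h^*\cT_{M_k}$ is nef if $(\Sym^k\cV)(u)$ is. The bundles
  $(\Sym^k\cV)(u)/\cO_T$ and $h^*E$ are the direct images of
  $\cO_{D_1}(D_1)$ and $\cO_{D_1}(D_1+D_2)$. Therefore
  \begin{equation}\label{eq:scroll}
    \deg h^*\cT_{M_k}-\deg h^*E\ =\ (n+2)\sigma-D_1\cdot D_2.
  \end{equation}
\end{example}

We will apply these constructions to prove our two main results.

\begin{theorem}
  A very general hypersurface of dimension $n\geq 2$ and degree
  $d\geq\min(2n,n+96)$ has covering gonality
  $d-\lfloor(\sqrt{16n+1}-1)/2\rfloor$.
\end{theorem}

\begin{theorem}
  Let $X$ be a very general hypersurface of dimension $n\geq 2$ and degree
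  $d\geq n+96$. Every dominant rational map from $X$ to a uniruled variety
  of dimension $n$ has degree at least $d-1$. In particular $\irr(X)=d-1$.
\end{theorem}

\begin{remark}
  The constant $96$ comes from the estimates in Section~\ref{sec:pencils},
  and we have not optimized it. We do not know whether these statements
  hold for all very general hypersurfaces of general type.
\end{remark}


\section{Pencils of degree at most $d$}
\label{sec:pencils}

In this section the deformations of a pencil are used to define a vector
bundle on $T$. We bound its degree from below and from above, and find that
for $d\geq n+96$ the two bounds are compatible only for collinear pencils.

Assume that $a\geq 2$. Fix a pencil $C$ of degree $\delta$, with
normalization $\tC$ of genus $g$ and projection $f:\tC\to T$. Put
$e:=\deg\cO_{\tC}(1)$ and $K:=\C(T)$. Let $\cV$ be the image of
$S_1\otimes\cO_T\to f_*\cO_{\tC}(1)$ and $\kappa$ its rank, so that the
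general fiber of $C$ spans a $\CP^{\kappa-1}$.

\begin{lemma}\label{le:span}
  We have $\kappa\leq 2\delta/(d-n)$.
\end{lemma}

\begin{proof}
  We use the theorem of Hou, Leung and Xiang~\cite{HLX}: if $A$ and $B$ are
  non-zero $K$-subspaces of a finite separable extension of $K$, then
  \begin{equation*}
    \dim AB\ \geq\ \dim A+\dim B-\dim\{x: xAB\subset AB\}.
  \end{equation*}
  We may assume $x_0\neq 0$ on $C$. Let $R\subset\C(C)$ be the $K$-span of
  the $x_i/x_0$. It has dimension $\kappa$, contains $1$ and generates
  $\C(C)$. By Lemma~\ref{le:cb}, $R^a\neq\C(C)$. The stabilizer $K'$ of
  $R^a$ is a field, of degree $s$ over $K$, and it contains the stabilizer
  of $R^i$ for $i\leq a$. Hence
  \begin{equation*}
    a\kappa-(a-1)s\ \leq\ \dim R^a\ \leq\ \delta-s.
  \end{equation*}
  The chain $K'\subset K'R\subset\cdots\subset K'R^a\subset\C(C)$ is
  strictly increasing, because a non-zero subspace stable under $R$ is the
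  whole field. So $(a+2)s\leq\delta$, and
  $a\kappa\leq\delta+(a-2)s\leq 2a\delta/(a+2)$.
\end{proof}

By the theorems of Clifford and Riemann--Roch, a line bundle $\cL$ with a
non-zero section on a curve of genus $g$ satisfies
\begin{equation}\label{eq:clifford}
  h^0(\cL)-1\ \leq\ \tfrac12\deg\cL+\left(\tfrac12\deg\cL-g\right)^+.
\end{equation}

\begin{lemma}\label{le:degree}
  Every integral curve $Z\subset X$ through a generic point has degree
  greater than $d/2$. In particular $e>d/2$.
\end{lemma}

\begin{proof}
  Suppose that $Z$ has degree $c\leq d/2$, and work on its normalization.
  Let $N$ and $N_0$ be the normal sheaves, modulo torsion, of the map to
  $\CP^{n+1}$ and of a general projection to $\CP^2$. The center of
  projection meets no tangent line, so there is an exact sequence
  $0\to\cO(1)^{n-1}\to N\to N_0\to 0$. By Lemma~\ref{le:adjoint}, $\cO(1)$
  is special, so $h^0(\cO(1))\leq c/2+1$. The genus $g'$ is at most
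  $\binom{c-1}{2}$ and $\deg N_0\leq 3c+2g'-2$. Using~\eqref{eq:clifford},
  \begin{equation*}
    h^0(N)\ \leq\ (n-1)\left(\frac c2+1\right)+3c-1+\binom{c-1}{2}.
  \end{equation*}

  The kernel of $dF:H^0(N)\to H^0(\cO(d))$ has dimension at least $n-1$, by
  Lemma~\ref{le:adjoint}. The derivations $\partial_G$ show that its image
  contains the restriction of $S_d$. The forms pulled back from the plane
  already span a space of dimension $cd+1-\binom{c-1}{2}$. Comparing the
  two estimates gives $cd\leq(n-1)c/2+c^2$. Thus $c\geq d-(n-1)/2>d/2$, a
  contradiction.
\end{proof}

For $0\neq\ell\in S_1$ let $H_\ell\subset\CP^{n+1}$ be the corresponding
hyperplane. We say that a curve in $\CP^{n+1}\times T$ has \emph{type}
$(c,\eta)$ if it is finite of degree $c$ over $T$ and $\cO_{\CP^{n+1}}(1)$
has degree $\eta$ on it.

\begin{lemma}\label{le:moving}
  Let $W_\ell\subset H_\ell\times T$ be an algebraic family of curves, flat
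  over $T$ and of type $(c,\eta)$, parametrized by a dense open set
  $\Omega\subset S_1$. If $2c<d$ then, for general $\ell$, the set
  $C\cap W_\ell$ has at most $d\eta$ points.
\end{lemma}

\begin{proof}
  Let $\mathbf W\subset\Omega\times\CP^{n+1}\times T$ be the total space
  and
  \begin{equation*}
    \mathbf C\ :=\ \{(\ell,p,t):\ell\in\Omega,\ (p,t)\in C,\ \ell(p)=0\}.
  \end{equation*}
  The variety $\mathbf C$ is irreducible and generically finite over
  $\Omega$. If $\mathbf C\not\subset\mathbf W$, then $C\cap W_\ell$ is
  empty for general $\ell$. Otherwise we replace $\mathbf W$ by a reduced
  irreducible component containing $\mathbf C$. This does not increase $c$
  or $\eta$, and we must prove that $e\leq d\eta$. If $F$ does not vanish
  on $\mathbf W$, it has at most $d\eta$ zeros on the general $W_\ell$ and
  we are done. So assume that $F$ vanishes on $\mathbf W$.

  A general linear projection $\pi:\CP^{n+1}\dashrightarrow\CP^1$ maps the
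  general $W_\ell$ birationally onto a reduced curve in $\CP^1\times T$.
  The equation $P_\ell$ of this curve has degree $c$ on the first factor
  and $\eta$ on the second. Shrinking $\Omega$, we choose it to depend
  regularly on $\ell$, and we regard it as a form on $\CP^{n+1}\times T$.
  For $x\in S_1$ let $\nabla_x$ be the derivative with respect to $\ell$ in
  the direction $x$. For $x,y\in S_1$ consider
  \begin{equation*}
    Q\ :=\ y\,\nabla_xP_\ell-x\,\nabla_yP_\ell.
  \end{equation*}
  If $(p,t)\in C$, then $P_\ell(p,t)=0$ for all $\ell$ vanishing at $p$.
  The form $y(p)x-x(p)y$ vanishes at $p$, so $Q$ vanishes on $\mathbf C$.
  Now $Q$ has bidegree $(c+1,\eta)$. If it is non-zero on $\mathbf W$, then
  counting its zeros on $W_\ell$ gives
  $e\leq(c+1)\eta+\eta c\leq d\eta$.

  It remains to exclude that $Q$ vanishes on $\mathbf W$ for all $x$, $y$
  and all general $\pi$. Near a general point, $\mathbf W$ is the graph of
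  a holomorphic map $(\ell,t)\mapsto w(\ell,t)\in\CP^{n+1}$. If $x(w)=0$,
  the vanishing of the forms $Q$ gives $(\nabla_xP_\ell)(w,t)=0$. The roots
  of $P_\ell(\cdot,t)$ in $\CP^1$ are simple, so differentiating
  $P_\ell(w,t)=0$ yields $\nabla_x(\pi\circ w)=0$. Varying $\pi$ we get
  $\nabla_xw=0$. This holds for $x$ in a hyperplane of $S_1$, so the
  closure $Z\subset X\times T$ of the image of $\mathbf W$ has dimension at
  most $2$.

  The irreducible variety $\{(\ell,p,t):(p,t)\in Z,\ \ell(p)=0\}$ has
  dimension $\dim\Omega+\dim Z-1$. It contains $\mathbf W$, which has
  dimension $\dim\Omega+1$. So $Z$ is a surface and the two varieties agree
  over $\Omega$. Hence the fibers of $Z\to T$ are curves of degree $c<d/2$
  in $X$. As $C\subset Z$, one of them contains a generic point. This
  contradicts Lemma~\ref{le:degree}.
\end{proof}

The lower bound uses the following special case of
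\cite[Theorems~4.2.10 and~4.3.3]{BH}.

\begin{theorem}[Macaulay, Gotzmann]\label{th:macaulay}
  Let $J$ be a homogeneous ideal in a polynomial ring $R$ over a field, and
  suppose that $c:=\dim(R/J)_k\leq k$ for some $k\geq 1$. Then
  $\dim(R/J)_{k+1}\leq c$. If equality holds, $J_k$ is the degree $k$ part
  of the ideal of a projective scheme of length $c$.
\end{theorem}

Recall also that a scheme of length $c\geq 1$ imposes independent
conditions in degrees at least $c-1$, and that it is cut out by forms of
degree $c$.

\begin{proposition}\label{prop:lower}
  Let $1\leq m\leq d$ and let $\cG=(S_m\otimes\cO_T)/\cK$ be a vector
  bundle of rank $r\leq d^2/8$. If the local sections of $\cK$ vanish on
  $C$, then
  \begin{equation*}
    \deg\cG\ \geq\ \frac ed\left(\binom{m+1}{2}-2r\right).
  \end{equation*}
\end{proposition}

\begin{proof}
  Take a general $\ell\in S_1$ and put $R:=S/(\ell)$. For $0\leq k\leq m$
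  let $\cG_k\subset\cG$ be the image of $\ell^{m-k}S_k\otimes\cO_T$, and
  let $\cB_k:=\cG_k/\cG_{k-1}$, with $\cG_{-1}=0$. Then $\cB_k$ is a
  coherent quotient of $R_k\otimes\cO_T$. Denoting its rank by $c_k$, we
  have $c_0=1$ and
  \begin{equation*}
    \sum c_k=r,\qquad\sum\deg\cB_k=\deg\cG,\qquad\deg\cB_k\geq 0.
  \end{equation*}

  The generic fiber of $\cB_k$ is $(R_k\otimes K)/J_k$, where $J_k$
  consists of the classes of those $v\in S_k\otimes K$ with
  $\ell^{m-k}v\in\cK\otimes K$. We claim that $R_1J_k\subset J_{k+1}$ for
  $k<m$; this is the prolongation property of fundamental forms
  (see~\cite{GH}). As $\ell$ is general, multiplication by $\ell^{m-k}$
  from $S_k\otimes K$ to $\cG\otimes K$ has constant rank near $\ell$. So
  an element $v$ of its kernel extends to an element $v+\varepsilon v'$ of
  the kernel for $\ell+\varepsilon x$, for any $x\in S_1$. The coefficient
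  of $\varepsilon$ gives
  \begin{equation*}
    \ell^{m-k-1}\bigl((m-k)xv+\ell v'\bigr)\ \in\ \cK\otimes K,
  \end{equation*}
  which proves the claim.

  By Theorem~\ref{th:macaulay}, the sequence $c_k$ is non-increasing from
  the first index with $c_k\leq k$. Consequently
  \begin{equation}\label{eq:hilbert}
    c_i\ \geq\ \min(i+1,c_k)\qquad\text{for }i\leq k.
  \end{equation}
  Call an index $k<m$ \emph{stable} if $c_{k+1}=c_k\leq k$. We will show
  that
  \begin{equation}\label{eq:stable}
    \deg\cB_k\ \geq\ (k+1-c_k)\,e/d\qquad\text{for stable }k.
  \end{equation}

  Put $c:=c_k$. By~\eqref{eq:hilbert}, $c^2/2<r$, so $2c<d$. By
  Theorem~\ref{th:macaulay}, $J_k$ defines a scheme of length $c$ over $K$.
  Its closure $W_\ell\subset H_\ell\times T$ is flat over $T$, of type
  $(c,\eta)$ say, and it varies algebraically with $\ell$. If $c=0$ it is
  empty and $\eta=0$. The quotient of $\cB_k$ by its torsion is the direct
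  image of $\cO_{W_\ell}(k)$, since both are locally free quotients of
  $R_k\otimes\cO_T$ with the same generic fiber. The direct image of
  $\cO_{W_\ell}(c-1)$ is globally generated, and each further twist raises
  the degree by $\eta$. If $\lambda$ is the length of the torsion of
  $\cB_k$, we obtain
  \begin{equation}\label{eq:torsion}
    \deg\cB_k\ \geq\ \lambda+(k+1-c)\eta.
  \end{equation}

  The curve $C$ meets $H_\ell\times T$ in $e$ points $(p,t)$, which lie
  over distinct points of $T$. Fix one of them. If
  $v\in S_k\otimes\cO_{T,t}$ maps to zero in $\cB_k$, then
  $\ell^{m-k}(v-\ell v')\in\cK$ for some $v'\in S_{k-1}\otimes\cO_{T,t}$.
  Hence $v-\ell v'$ vanishes on $C$, and $v(p,t)=0$. So evaluation at $p$
  factors through the fiber of $\cB_k$ at $t$. If $\cB_k$ has no torsion at
  $t$, this means that $p$ satisfies all the equations of degree $k$ of the
  fiber of $W_\ell$. As $c\leq k$, it follows that $(p,t)\in W_\ell$.
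  Lemma~\ref{le:moving} now gives $e\leq\lambda+d\eta$. Together
  with~\eqref{eq:torsion} and $k+1-c\leq d$, this proves~\eqref{eq:stable}.

  We finish by summing. The sum of $k+1-c_k$ over all $k<m$ is at least
  $\binom{m+1}{2}-r$. A positive term with non-stable index has
  $c_{k+1}<c_k\leq k$, and the values $c_k$ of such terms are positive and
  distinct. By~\eqref{eq:hilbert} each such term is at most
  $\#\{i:c_i\geq c_k\}$. So these terms add up to at most
  $\sum_{c\geq 1}\#\{i:c_i\geq c\}=r$. The stable indices therefore
  contribute at least $\binom{m+1}{2}-2r$.
\end{proof}

Next we construct the bundle to which this will be applied.

\begin{proposition}\label{prop:upper}
  There is a vector bundle $\cG=(S_d\otimes\cO_T)/\cK$ such that the local
  sections of $\cK$ vanish on $C$ and
  \begin{align*}
    \rk\cG\ &\leq\ (n+2)\kappa+(\kappa-1)\delta,\\
    \deg\cG\ &\leq\ (n+2)\kappa e/\delta+\kappa e+g+2\delta-2.
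  \end{align*}
\end{proposition}

\begin{proof}
  Write $\cV=\bigoplus\cO(v_i)$, with $v_i\geq 0$. Since
  $\cV\subset f_*\cO_{\tC}(1)$, each line bundle
  $\cO_{\tC}(1)\otimes f^*\cO(-v_i)$ has a non-zero section. So
  $v_i\leq e/\delta$ and $\deg\cV\leq\kappa e/\delta$.

  The splitting gives $\CP(\cV)$ a model over $\Q$. The map from $\tC$ to
  $\CP^{n+1}$ is the composition of a map $h:\tC\to\CP(\cV)$ with the map
  defined by the images $A=(A_0,\ldots,A_{n+1})$ of the coordinates in
  $H^0(\cV)$. Let $N$ be $N_h$ modulo torsion, a bundle of rank $\kappa-1$.
  We define $\cG$ as the image of
  \begin{equation*}
    S_d\otimes\cO_T\longrightarrow\cV^{n+2}\oplus f_*N,\qquad
    G\longmapsto(\partial_GA,\partial_Gh).
  \end{equation*}
  The section $F(A)$ vanishes along $h$. Applying $\partial_G$ we get, on
  $\tC$,
  \begin{equation*}
    G(A)+\sum_i\frac{\partial F}{\partial x_i}(A)\,\partial_GA_i
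    +d\bigl(F(A)\bigr)(\partial_Gh)\ =\ 0.
  \end{equation*}
  So the restriction map $S_d\otimes\cO_T\to f_*\cO_{\tC}(d)$ factors
  through $\cG$, as required. The bound on the rank is clear. As $\cG$ is
  globally generated, for a general fiber $\Gamma$ of $f$ we have
  \begin{equation*}
    \deg\cG\ =\ h^0(\cG(-1))\ \leq\ (n+2)\deg\cV+h^0(N(-\Gamma)).
  \end{equation*}

  The relative Euler sequence gives a generically surjective map from
  $\bigoplus\cO_{\tC}(1)\otimes f^*\cO(-v_i)$ to $N$, and it shows that
  $\deg N\leq 2g+b$, where $b:=\kappa e+2\delta-2\geq 0$. Thus $N$ is
  generically generated by global sections, and it has a filtration whose
  quotients are line bundles $\cL_i$ with non-zero sections. We have
  $h^0(\cL_i(-\Gamma))\leq h^0(\cL_i)-1$. Adding the
  inequalities~\eqref{eq:clifford} for the $\cL_i$ gives
  \begin{equation*}
    h^0(N(-\Gamma))\ \leq\ \tfrac12\deg N+\left(\tfrac12\deg N-g\right)^+
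    \ \leq\ g+b.\qedhere
  \end{equation*}
\end{proof}

\begin{theorem}\label{th:collinear}
  If $d\geq n+96$, every pencil of degree $\delta\leq d$ is collinear.
\end{theorem}

\begin{proof}
  Suppose that $C$ is not collinear, and let $m:=\lfloor d/2\rfloor$. By
  Lemma~\ref{le:cb}, the image of $S_m\otimes\cO_T$ in $f_*\cO_{\tC}(m)$
  has full rank $\delta$. Its degree is therefore at most $me+1-g-\delta$.
  Applying Proposition~\ref{prop:lower} to this image, we find
  \begin{equation*}
    g+\delta-1\ \leq\ e\left(m-\frac{m^2}{2d}+2\right)\ \leq\
    e\left(\frac{3d}{8}+2\right).
  \end{equation*}
  By Lemma~\ref{le:degree}, $\delta<2e$. So $g+2\delta-2\leq e(3d/8+4)$.

  Now let $\cG$ be the bundle of Proposition~\ref{prop:upper} and $r$ its
  rank. By Lemma~\ref{le:span}, $\kappa\leq\delta/48\leq d/48$. Hence
  $r\leq 2\kappa d\leq d^2/24$, and $2r/d\leq(n+2)/24+2\kappa-2$. Comparing
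  Propositions~\ref{prop:lower} and~\ref{prop:upper} and dividing by $e$,
  \begin{equation*}
    \frac d2-\frac{n+2}{24}-2\kappa+2\ \leq\
    \frac{n+2}{48}+\kappa+\frac{3d}{8}+4.
  \end{equation*}
  Since $3\kappa\leq d/16$, this gives $d\leq n+34$, a contradiction.
\end{proof}


\section{Covering gonality}
\label{sec:covgon}

Let $j_n:=\lfloor(\sqrt{16n+1}-1)/2\rfloor$. It is the largest integer $j$
with $\binom{j+1}{2}\leq 2n$, and $2\leq j_n<d$. The upper bound
in~\eqref{eq:formula} comes from the singular plane sections found
in~\cite{BCFS} for $d\geq 2n$. We give a direct proof of their existence
that covers all $d\geq n+2$.

\begin{proposition}\label{prop:planes}
  We have $\covgon(X)\leq d-j_n$.
\end{proposition}

\begin{proof}
  Put $j:=j_n$ and fix a general point $x\in X$. It lies on no line of $X$.
  It suffices to find a plane $\Pi\ni x$ and a point $p\in\Pi$ at which
  $F|_\Pi$ has multiplicity at least $j$. Indeed, projection from $p$ is
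  then non-constant, of degree at most $d-j$, on a component of $X\cap\Pi$
  through $x$.

  The pairs $(p,\Pi)$ form a smooth projective variety, and the condition
  is the vanishing of a section of a bundle of jets. The set of forms
  $G\in S_d$ for which this section has a zero is closed. It is dense as
  soon as, for one $G$, the section has a zero where its derivative is
  surjective.

  Take affine coordinates $y,z,w_1,\ldots,w_{n-1}$ with $x$ at infinity on
  the $y$-axis. Let $p$ be the origin, $\Pi=\{w=0\}$ and
  $G=y^j+z^j+\sum w_iG_i(y,z)$, with $\deg G_i<j$. The nearby planes
  through $x$ have equations $w_i=b_i+b_i'z$. So the image of the
  derivative is spanned by $y^{j-1}$, $z^{j-1}$ and the pairs $G_i,zG_i$,
  inside $\C[y,z]/(y,z)^j$. The quotient $B$ of this ring by $y^{j-1}$ and
  $z^{j-1}$ has dimension at most $2(n-1)$. We must span it by $n-1$ pairs
  $v,zv$.

  This is clear for $j=2$. For $j\geq 3$, $B$ is a sum of cyclic
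  $\C[z]$-modules of length at least $2$. Using one pair for each two
  dimensions, we reduce to summands of length $3$. Two of these, with
  generators $v$ and $v'$, are spanned by the three pairs coming from $v$,
  $v'$ and $z^2v+zv'$. A single one needs two pairs. So
  $\lceil\frac12\dim B\rceil\leq n-1$ pairs suffice.
\end{proof}

We turn to the lower bound. Assume that $d\geq\min(2n,n+96)$ and that $C$
is a pencil of degree $\delta=d-j$ with
\begin{equation}\label{eq:assumption}
  \binom{j+1}{2}\ \geq\ 2n+1.
\end{equation}
Then $j\geq 3$, and $C$ is collinear. For $d\geq n+96$ this is
Theorem~\ref{th:collinear}. For $d\geq 2n$ it follows from
Lemma~\ref{le:cb}, because $\delta\leq d-3\leq 2a+1$.

As $\delta\geq 2$, the fibers of $C$ span a family of lines $L_t$, for
which we use the notation of Example~\ref{ex:scroll}. The line $L_{t_0}$
contains the generic point $q$, so it is not contained in $X$. Hence the
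family is not constant, and $q$ is algebraic over $k_0(L_{t_0})$. The last
assertion of Theorem~\ref{th:principle} therefore applies to every map $h$
considered in this section. Write
\begin{equation*}
  \cV=\cO(\alpha)\oplus\cO(\beta),\qquad 0\leq\alpha\leq\beta,\qquad
  \sigma=\alpha+\beta,\qquad\gamma:=\beta-\alpha,
\end{equation*}
and let $p_t\in L_t$ be the point defined by the quotient
$\cV\to\cO(\alpha)$.

\begin{lemma}\label{le:contact}
  The restriction of $F$ to $L_t$ vanishes to order at least $j$ at $p_t$.
\end{lemma}

\begin{proof}
  On $\CP(\cV)$ the form $F$ cuts out $C+D$, with
  $C\in|\delta H+u\Lambda|$ and $D\in|jH-u\Lambda|$. The equation of $D$ is
  a non-zero section of
  \begin{equation}\label{eq:residual}
    (\Sym^j\cV)(-u)\ =\ \bigoplus_{i=0}^j\cO(j\beta-i\gamma-u),
  \end{equation}
  so $u\leq j\beta$. The curve $C$ meets the section $t\mapsto p_t$
  properly, so $\delta\alpha+u\geq 0$. Thus $(\Sym^\delta\cV)(u)$ is nef,
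  and we can use Example~\ref{ex:scroll} with $D_1=C$.

  Theorem~\ref{th:principle} gives a quotient $\cQ$ of $\cK$ with
  $\rk\cQ\leq n$ and $\deg\cQ<(n+2)\sigma-C\cdot D$. Since $\cI(\sigma)$ is
  nef, $\deg\cQ(\sigma)$ is at least the sum of the negative degrees
  occurring in the twist of~\eqref{eq:residual} by $\cO(\sigma)$. We also
  have $C\cdot D=\delta j\sigma-(\delta-j)u$. It follows that
  \begin{equation}\label{eq:phi}
    \Phi(u)\ :=\ \delta j\sigma-(\delta-j)u
    -\sum_{i=0}^j(u-j\beta+i\gamma-\sigma)^+\ <\ (2n+2)\sigma.
  \end{equation}

  Suppose first that $\delta<j$. As $\delta\geq d-n$, this forces $d<2n$.
  So $d\geq n+96$, $\delta\geq 96$ and $j>d/2$. The function $\Phi$ is
  concave, and at the ends of the interval $[-\delta\alpha,j\beta]$ we have
  \begin{equation*}
    \Phi(-\delta\alpha)=\delta(j\beta+\delta\alpha)\geq
    \frac{\delta d}{2}\sigma,\qquad
    \Phi(j\beta)\geq j^2\beta-\binom j2\gamma\geq\binom j2\sigma.
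  \end{equation*}
  Both values exceed $(2n+2)\sigma$, contradicting~\eqref{eq:phi}.

  So $\delta\geq j$. As $u\leq j\sigma$, we get $C\cdot D\geq j^2\sigma$.
  If $u\leq j\beta-\gamma$, the sum in~\eqref{eq:phi} is at most
  $\binom{j-1}{2}\sigma$. Then
  \begin{equation*}
    2n+2\ >\ j^2-\binom{j-1}{2}\ =\ \binom{j+1}{2}+j-1,
  \end{equation*}
  contradicting~\eqref{eq:assumption}. Hence $u>j\beta-\gamma$, and only
  the summand $i=0$ of~\eqref{eq:residual} has sections. This means that
  $D$ contains the section $t\mapsto p_t$ with multiplicity $j$.
\end{proof}

The next lemma leaves only the exceptional dimensions of~\cite{BCFS}, and
attaches a plane to each line. The use of maps of rank one goes back to
Voisin~\cite{Vo} and Clemens~\cite{Cl2}. The comparison with the degree of
the resulting scroll is an idea of Coskun and Riedl~\cite{CR}.

\begin{lemma}\label{le:plane}
  Equality holds in~\eqref{eq:assumption}, $j\geq 5$, and $\rho:=n+1-j$
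  equals $(j-1)(j-2)/4$. Moreover, there is a subbundle $\cI'\subset\cI$ of
  corank one such that $\tau:=-\deg\cI'\geq 0$ satisfies
  \begin{equation}\label{eq:tau}
    \rho\tau+d\alpha\ <\ \sigma.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $M$ be the variety of flags $p\in L$, of dimension $2n+1$. Let $E$
  have fibers $H^0(\cO_{jp}(d))$, where $jp$ is taken as a divisor on $L$.
  By Lemma~\ref{le:contact}, Theorem~\ref{th:principle} applies to
  $h(t)=(p_t,L_t)$. We compute
  \begin{align*}
    \deg h^*\cT_M\ &=\ (n+2)\sigma-\gamma\ =\ (n+1)\sigma+2\alpha,\\
    \deg h^*E\ &=\ \sum_{i=0}^{j-1}\bigl(i\beta+(d-i)\alpha\bigr)\ =\
    \binom j2\sigma+j(\delta+1)\alpha.
  \end{align*}
  Put $\epsilon:=\binom{j+1}{2}-2n-1\geq 0$, and note that
  $j(\delta+1)-2\geq d$. We obtain a quotient $\cQ$ of $\cK$ with
  $\rk\cQ\leq\rho$ and $\deg\cQ<-(\rho-1+\epsilon)\sigma-d\alpha$.

  Let $\cQ_1\subset\cQ$ be the image of $\cI\otimes S_{d-1}$. Then
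  $\cQ/\cQ_1$ is a quotient of the nef bundle $(\Sym^\delta\cV)(j\beta)$.
  Therefore
  \begin{equation}\label{eq:q1}
    -\sigma\rk\cQ_1\ \leq\ \deg\cQ_1\ <\ -(\rho-1+\epsilon)\sigma-d\alpha.
  \end{equation}
  It follows that $\epsilon=0$ and $\rk\cQ_1=\rho$. Now $\binom{j+1}{2}$ is
  odd and $j\geq 3$, so $j\geq 5$. Also $\rho=(j-1)(j-2)/4\geq 3$.

  Each $G\in S_{d-1}$ defines a map $\cI\to\cQ_1$. If one of these had rank
  at least $2$, then $\rho-1$ of them would generate a subsheaf of full
  rank. Subsheaves of $\cI^{\oplus(\rho-1)}$ have non-positive degree, so
  we would get $\deg\cQ_1\geq-(\rho-1)\sigma$, against~\eqref{eq:q1}. Thus,
  at the generic point of $T$, we have a linear space of maps of rank at
  most one. Its non-zero elements have a common image or a common kernel,
  and the first case is excluded by $\rho>1$. Let $\cI'$ be the subbundle
  defined by the common kernel. Modulo torsion, $\cQ_1$ is a quotient of a
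  sum of copies of $\cI/\cI'=\cO(\tau-\sigma)$. So
  $\deg\cQ_1\geq\rho(\tau-\sigma)$, and~\eqref{eq:q1} gives~\eqref{eq:tau}.
\end{proof}

\begin{proposition}\label{prop:covgon}
  If $d\geq\min(2n,n+96)$, every pencil has degree at least $d-j_n$.
\end{proposition}

\begin{proof}
  Otherwise~\eqref{eq:assumption} holds and the preceding lemmas apply. The
  bundle $\cV':=(S_1\otimes\cO_T)/\cI'$ is nef, of rank $3$ and degree
  $\tau$, and it defines planes $\Pi_t\supset L_t$. Put
  \begin{equation*}
    \cU:=\ker(\cV'\to\cO(\alpha)),\qquad
    \cL:=\cI/\cI'=\cO(\tau-\sigma)\ \subset\ \cU.
  \end{equation*}
  These are the linear forms on $\Pi_t$ that vanish at $p_t$ and on $L_t$
  respectively. The two summands of $\cU$ have degrees at most $\tau$, with
  sum $\tau-\alpha$. So both degrees lie in $[-\alpha,\tau]$. Let $M$ be
  the variety of flags $p\in L\subset\Pi$, of dimension $3n$, and let
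  $h(t)=(p_t,L_t,\Pi_t)$.

  Let $i\geq 1$ be the multiplicity of $F|_{\Pi_t}$ at $p_t$ for general
  $t$, possibly infinite. Suppose that $i\geq j$. Then we can apply
  Theorem~\ref{th:principle} to the bundle of jets of order $j-1$ at $p$
  along $\Pi$, which has rank $\binom{j+1}{2}=2n+1$. This gives
  $\rk\cQ\leq 3n-(2n+1)-n<0$, which is absurd.

  So $i<j$. The leading form of $F|_{\Pi_t}$ at $p_t$ vanishes on $L_t$, by
  Lemma~\ref{le:contact}. It is thus a non-zero section of
  $\cL\otimes(\Sym^{i-1}\cU)((d-i)\alpha)$, and
  \begin{equation}\label{eq:leading}
    \sigma\ \leq\ i\tau+(d-i)\alpha.
  \end{equation}
  Comparing with~\eqref{eq:tau} we get $\rho<i\leq j-1$. As
  $\rho=(j-1)(j-2)/4$, the only possibility is $j=5$, $n=7$, $\rho=3$ and
  $i=4$.

  In this case let $E$ be the quotient of $S_d\otimes\cO_M$ by the forms
  that vanish at $p$ to order $4$ on $\Pi$ and to order $5$ on $L$. It has
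  rank $11$, while $\dim M=21$. The bundle $h^*E$ is filtered with
  quotients $(\Sym^k\cU)((d-k)\alpha)$, for $0\leq k\leq 3$, and
  $\cO(4\beta+(d-4)\alpha)$. The bundle $h^*\cT_M$ is filtered with
  quotients $\cO(-\gamma)$, $\cL^{-1}\otimes\cV$ and
  $(\cI')^\vee\otimes\cV'$. Hence
  \begin{equation*}
    \deg h^*E=4\sigma+10\tau+(11d-38)\alpha,\qquad
    \deg h^*\cT_M=2\sigma+7\tau+2\alpha.
  \end{equation*}
  Theorem~\ref{th:principle} gives a quotient $\cQ$ of $\cK$ with
  \begin{equation*}
    \rk\cQ\leq 3,\qquad\deg\cQ<-2\sigma-3\tau-(11d-40)\alpha.
  \end{equation*}
  Modulo $\cI'\cdot S_{d-1}$, the bundle $\cK$ is generated by copies of
  $\cL\otimes\Sym^3\cU$ and $\Sym^5\cU$. By~\eqref{eq:tau},
  $\sigma-\tau>2\tau+d\alpha$. So all the summands of these two bundles and
  of $\cI'$ have degree at least $\tau-\sigma-3\alpha$, a negative number.
  Thus $\deg\cQ\geq 3(\tau-\sigma-3\alpha)$. We conclude that
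  $\sigma>6\tau+(11d-49)\alpha$, which contradicts~\eqref{eq:leading}.
\end{proof}

Generic points are Zariski dense in $X$, so
Propositions~\ref{prop:planes} and~\ref{prop:covgon} together prove

\begin{theorem}\label{th:covgon_main}
  Let $X\subset\CP^{n+1}$ be a very general hypersurface of dimension
  $n\geq 2$ and degree $d\geq\min(2n,n+96)$. Then
  \begin{equation*}
    \covgon(X)\ =\ d-\left\lfloor\frac{\sqrt{16n+1}-1}{2}\right\rfloor.
  \end{equation*}
\end{theorem}


\section{Degree of irrationality}
\label{sec:irr}

In this section $d\geq n+96$. Since $j_n<2\sqrt n<d/2$,
Proposition~\ref{prop:covgon} shows that every pencil has degree greater
than $d/2$. Let $f:X\dashrightarrow Y$ be a dominant rational map of degree
$\delta=d-j\leq d$ to a uniruled variety of dimension $n$. As
in~\cite{BCD,BDELU}, we first show that the fibers of $f$ span a congruence
of lines of order one.

\begin{proposition}\label{prop:congruence}
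  The general fiber of $f$ spans a line. Replace $Y$ by a smooth projective
  model on which these lines define a morphism to the Grassmannian, and let
  $\cP\to Y$ be the associated $\CP^1$-bundle. Then the natural map
  $\pi:\cP\to\CP^{n+1}$ is birational, and $\pi^*X=X'+\Delta$, where $X'$
  is the graph of $f$ and $\pi(\Delta)$ has codimension at least $2$.
\end{proposition}

\begin{proof}
  Let $y\in Y$ be very general. Then $f$ is \'etale over $y$ and the points
  of $f^{-1}(y)$ are generic. Pull back $f$ to a rational curve $T\to Y$
  through $y$. Each component through a point of $f^{-1}(y)$ is a pencil,
  so it has degree greater than $d/2$. Hence there is only one such
  component. It is collinear by Theorem~\ref{th:collinear}, so $f^{-1}(y)$
  spans a line. This line is not contained in $X$, so $\pi$ is dominant.

  A component of $\pi^*X$ that dominates $X$ also dominates $Y$, because
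  $X$ is not covered by lines. Pulling back rational curves of $Y$ to it
  produces pencils, so its degree over $Y$ is greater than $d/2$. The whole
  divisor $\pi^*X$ has degree $d$ over $Y$. So $X'$ is the only such
  component, and it has multiplicity one. Therefore $\pi_*\pi^*X=X$, and
  $\pi$ has degree one.
\end{proof}

The divisor $\Delta$ has degree $j$ over $Y$. To bound $j$ we apply
Theorem~\ref{th:principle} to the lines of the congruence that meet a
general line.

\begin{proposition}\label{prop:residual}
  We have $j\leq 1$.
\end{proposition}

\begin{proof}
  Suppose that $j\geq 2$. There is an open set $U\subset\CP^{n+1}$,
  disjoint from $\pi(\Delta)$ and with complement of codimension at least
  $2$, over which $\pi$ is an isomorphism. Each $x\in U$ determines a line
  $L_x\ni x$ of the congruence, on which $\Delta$ cuts a divisor of degree
  $j$ not containing $x$. This defines a morphism $U\to M_j$ along which
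  $s_F$ vanishes. Identify $T$ with a general line, which lies in $U$. Let
  $h:T\to M_j$ be the restriction, and use the notation of
  Example~\ref{ex:scroll}.

  The lines $L_t$, $t\in T$, are not coplanar. Otherwise any two general
  lines of the congruence would meet. As they cover $\CP^{n+1}$, they would
  all pass through one point $o$. A general line through $o$ meets
  $\pi(\Delta)$ at most in $o$, where $X$ has multiplicity at most one, so
  we would have $j\leq 1$. It follows that $\cI$ has at least two summands
  of negative degree. Hence $\sigma\geq 2$ and $\cI(\sigma-1)$ is nef.

  The points $t\in L_t$ form a section of $\CP(\cV)$, given by an exact
  sequence $0\to\cO(\sigma-1)\to\cV\to\cO(1)\to 0$. So $\cV(-1)$ is nef.
  The divisor $D_1$ induced by $\Delta$ is disjoint from this section, so
  $D_1\in|jH-j\Lambda|$ and $D_2\in|\delta H+j\Lambda|$. In particular
  $h^*\cT_{M_j}$ is nef and
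  \begin{equation*}
    D_1\cdot D_2\ =\ j\delta(\sigma-1)+j^2.
  \end{equation*}

  The morphism $U\to M_j$ has generic rank $n$ and is constant along the
  lines $L_x$. Along $T$, the image $\cA\subset\ker\mu$ of its differential
  is therefore isomorphic to the bundle of normal spaces to $L_t$ at $t$.
  This is $\cI^\vee(1)$, of rank $n$ and degree $\sigma+n$.
  Theorem~\ref{th:principle} gives a quotient $\cQ$ of $\cK$ of rank at
  most $n$. Both $\cI(\sigma-1)$ and $(\Sym^\delta\cV)(j)$ are nef, so
  $\deg\cQ\geq-n(\sigma-1)$. Substituting in~\eqref{eq:principle}
  and~\eqref{eq:scroll}, we find
  \begin{equation*}
    j\delta(\sigma-1)+j^2\ \leq\ (2n+1)(\sigma-1)+1.
  \end{equation*}
  But $j,\delta\geq 2$, so $j\delta\geq 2(d-2)\geq 2n+2$. This is a
  contradiction.
\end{proof}

Projection from a point of $X$ has degree $d-1$. Combining this with
Proposition~\ref{prop:residual}, we arrive at

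\begin{theorem}\label{th:irr_main}
  Let $X\subset\CP^{n+1}$ be a very general hypersurface of dimension
  $n\geq 2$ and degree $d\geq n+96$. Every dominant rational map from $X$
  to a uniruled variety of dimension $n$ has degree at least $d-1$. In
  particular $\irr(X)=d-1$.
\end{theorem}


\end{document}
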